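\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\GM}{{\mathcal G}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[Optimal Lebesgue constants on continua]
{The optimal Lebesgue constant of Lagrange interpolation on an arbitrary planar continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a factor $N^{o(1)}$, the smallest Lebesgue constant that can be achieved with $N$ nodes on any continuum of the complex plane. It is given by an explicit integral over the level curve $\{g=1/N\}$ of the Green function. No regularity is assumed, and the estimates are uniform in the continuum. We also extend Faber's lower bound $c\ln N$ to all continua, with an absolute constant.

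As an application, the worst possible growth exponent of the optimal Lebesgue constants is exactly the Carleson--Jones exponent of the coefficient problem for univalent functions. Hence every continuum carries nodes with Lebesgue constant $O(N^{0.47})$, while on the von Koch snowflake all nodes have Lebesgue constant at least a power of $N$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Optimal nodes for a continuum}

Throughout, $K\subset\C$ is a \emph{continuum}, i.e. a compact connected set with more than one point. To a set $Z=\{z_1,\ldots,z_N\}\subset K$ of distinct nodes we attach the fundamental Lagrange interpolation polynomials (FLIPs, as in \cite{Ir}) and the Lebesgue constant:
\[
l_k(z)=\prod_{j\neq k}\frac{z-z_j}{z_k-z_j},\qquad
\Lambda(Z,K)=\max_{z\in K}\sum_{k=1}^N|l_k(z)|.
\]
The best stability that interpolation can have on $K$ is measured by
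\[
\Lambda_N(K)=\inf\{\Lambda(Z,K):\ Z\subset K,\ \#Z=N\}.
\]

The FLIPs of a Fekete set are bounded by $1$, so $\Lambda_N(K)\leq N$. Irigoyen \cite{Ir} proved that the FLIPs of Leja points for the disk are uniformly bounded, and deduced polynomial estimates for sets with Alper-smooth boundary. Ouna\"ies \cite{Ou} then obtained the sharp bound $N$ for the Lebesgue constant of Leja points for the disk. On other sets, Leja points have subexponential Lebesgue constants \cite{To}, and polynomial ones on uniformly perfect subsets of $\R$ \cite{AN,Pou}. None of these estimates goes below the Fekete bound.

The order of $\Lambda_N(K)$ is $\ln N$ for an interval, by Faber's theorem \cite{Fa}. Fej\'er points, suitably adjusted, give $O(\ln N)$ on smooth curves and arcs, and $O(\ln^2N)$ on an L-shaped arc; see \cite{CZ} and the references there. For a general continuum we know of no upper bound better than $N$, and of no unbounded lower bound. Our purpose is to find the growth of $\Lambda_N(K)$ for all continua.

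\subsection{Main results}

Since $\Lambda_N(K)$ is invariant under similarities, we always assume that the logarithmic capacity $\capa K$ is $1$. Let $\Omega$ be the unbounded component of $\C\setminus K$, and let
\[
\psi(w)=w+b_0+b_1/w+\cdots
\]
map $\{|w|>1\}$ conformally onto $\Omega$. The Green function is $g=\ln|\psi^{-1}|$ on $\Omega$ and $g=0$ elsewhere. We write $\Gamma_t=\{g=t\}$ and
\[
J_N(K)=\max_{z\in K}\int_{\Gamma_{1/N}}\frac{|d\zeta|}{|\zeta-z|}.
\]

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. For every $\eps>0$ there is $N_0(\eps)$ such that, for every continuum $K$ and all $N\geq N_0(\eps)$,
\[
\frac{J_N(K)}{(\ln N)^{C}}\;\leq\;\Lambda_N(K)\;\leq\;N^{\eps}J_N(K).
\]
The upper bound holds for a set of nodes whose FLIPs are all bounded by $N^\eps$ on $K$.
\end{theorem}

Thus $\Lambda_N(K)=N^{o(1)}J_N(K)$ uniformly in $K$. Slits, cusps, spirals and fractal boundaries are allowed, and $K$ need not be locally connected. We do not know whether the factor $N^\eps$ can be replaced by a constant. The nodes are obtained by a random construction, and they are not nested.

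When $J_N(K)$ is small, the following result gives a better lower bound. Its order is attained by the disk.

\begin{theorem}\label{faber}
There is an absolute constant $c>0$ such that $\Lambda_N(K)\geq c\ln N$ for every continuum $K$ and all $N\geq2$.
\end{theorem}

Connectedness cannot be omitted: on some Cantor sets the Lebesgue constants tend to $1$ along a subsequence \cite{GP}.

\subsection{Application to the worst continuum}

Let $\lambda_N$ be the supremum of the length of $\Gamma_{1/N}$ over all continua of capacity $1$, and put
\[
\beta=\limsup_{N\to\infty}\frac{\ln\lambda_N}{\ln N}.
\]
Carleson and Jones \cite{CJ} proved that $\beta$ is also the growth exponent of $N\sup_\psi|b_N|$, and that it is the supremum of the length exponents of individual continua. It is the value at $1$ of the universal integral means spectrum of bounded univalent functions. They conjectured that $\beta=1/4$. The bounds $0.23\leq\beta\leq0.46$ are proved in \cite{Be,HS}.

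\begin{theorem}\label{worst}
We have $\sup_K\Lambda_N(K)=N^{o(1)}\lambda_N$, the supremum being over all continua. In particular
\[
\limsup_{N\to\infty}\frac{\ln\sup_K\Lambda_N(K)}{\ln N}=\beta .
\]
\end{theorem}

So finding the best universal exponent for Lagrange interpolation is equivalent to solving the Carleson--Jones problem. The Fekete exponent $1$ can be lowered to $0.47$ on every continuum, and no exponent below $0.23$ works for all of them. Lebesgue's inequality gives the following consequence.

\begin{corollary}\label{conv}
Every continuum $K$ carries a triangular array of nodes whose interpolation polynomials converge uniformly to $f$ whenever the error of best polynomial approximation of degree $N$ to $f$ on $K$ is $O(N^{-\alpha})$ for some $\alpha>\beta$.
\end{corollary}

\subsection{Application to regular and fractal boundaries}

Recall that $\partial\Omega$ is Ahlfors regular if its length in every disk of radius $r$ is at most $Ar$, for some constant $A$. This includes boundaries made of finitely many smooth arcs, with any corners, cusps and junctions.

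\begin{corollary}\label{examples}
If $\partial\Omega$ is Ahlfors regular, then $\Lambda_N(K)=N^{o(1)}$. If $\partial\Omega$ is a quasicircle of Hausdorff dimension greater than $1$, for instance the von Koch snowflake, then $\Lambda_N(K)\geq N^{c(K)}$ for large $N$, with $c(K)>0$.
\end{corollary}

\subsection{The method}

The lower bounds come from the partial fraction expansion of the reciprocal of the node polynomial. The upper bound requires a polynomial with well separated zeros \emph{on $K$} whose logarithm approximates $Ng$ with an error $o(\ln N)$. Discretizing a measure by matching moments is a classical idea, see \cite{Yu,TV,An}. The difficulty here is that a fraction of a node cannot simply be pushed along $K$ to a neighbouring place, because large parts of $K$ may carry almost no harmonic measure.

We replace $K$ by a family of small conductors and round their charges to integers. Connectedness enters through Proposition~\ref{key}, which shows that at each stage of the rounding some unit charge can be transferred at a small cost. The rounding itself is the nearest plane procedure of Babai \cite{Ba}, randomized in the spirit of Klein \cite{Kl}. Inside each conductor we use iterated rounding in the manner of Beck and Fiala \cite{BF}.

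\section{Reminders and preliminary results}

\subsection{Reminders}

The letters $C,c$ denote positive absolute constants that may change from line to line. A subscript indicates dependence on a parameter. We write $B(z,r)$ for an open disk. We use the following standard facts, for which see \cite{GM,Pom}.

\begin{itemize}
\item A continuum of diameter $d$ has capacity between $d/4$ and $d/2$.
\item (Beurling's estimate.) If a closed connected set $X$ meets $\overline{B(z,r)}$ and $\partial B(z,R)$, then the harmonic measure of $\partial B(z,R)$ in $B(z,R)\setminus X$ is at most $C\sqrt{r/R}$ at $z$.
\item Let $\sigma$ be a compactly supported signed measure of total mass $0$ and finite energy $I(\sigma)=-\iint\ln|x-y|\,d\sigma\,d\sigma$. For $f$ continuous with finite Dirichlet integral,
\begin{equation}\label{energy}
\Big|\int f\,d\sigma\Big|^2\leq I(\sigma)\cdot\frac1{2\pi}\int_\C|\nabla f|^2 .
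\end{equation}
\end{itemize}

For $0<t\leq4$ we set $\zeta_{t,\theta}=\psi(e^{t+i\theta})$ and $\rho_{t,\theta}=t\,|\partial_\theta\zeta_{t,\theta}|$.

\begin{lemma}\label{koebe}
\begin{enumerate}
\item[(i)] We have $ct^2\leq\rho_{t,\theta}\leq C$ and $c\rho_{t,\theta}\leq\dist(\zeta_{t,\theta},K)\leq2\rho_{t,\theta}$. For $y\in K$, the gradients in $(t,\theta)$ of $\ln\rho_{t,\theta}$ and $\ln|\zeta_{t,\theta}-y|$ are at most $C/t$.
\item[(ii)] If $t\leq1$ and $|\theta-\varphi|\leq\pi$, then $|\zeta_{t,\theta}-\zeta_{t,\varphi}|\leq C\rho_{t,\theta}(1+|\theta-\varphi|/t)^C$. If also $|\theta-\varphi|\geq t$, then $|\zeta_{t,\theta}-\zeta_{t,\varphi}|\geq c\rho_{t,\theta}$.
\item[(iii)] If $t\leq1$, $y\in\C$ and $\Theta=\{\theta\in[0,2\pi]:\rho_{t,\theta}+|\zeta_{t,\theta}-y|\leq r\}$, then $t^{-1}\int_\Theta\rho_{t,\theta}^2\,d\theta\leq Cr^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
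The bounds on $\rho$ follow from $1-|w|^{-2}\leq|\psi'(w)|\leq(1-|w|^{-2})^{-1}$. Harnack's inequality for $g$ gives $\dist(\zeta_{t,\theta},K)\leq2\rho_{t,\theta}$. The rest of (i), and the lower bound in (ii), are Koebe's theorems for $\psi(e^\tau)$ in the disk $B(t+i\theta,t/2)$.

For the upper bound in (ii), increase $t$ to $\max(t,|\theta-\varphi|)$, change $\theta$ to $\varphi$, come back to $t$, and use (i) along this path. For (iii), the points $\zeta_{t',\theta}$ with $t\leq t'\leq2t$ and $\theta\in\Theta$ lie in $B(y,Cr)$, and they cover an area at least $ct^{-1}\int_\Theta\rho_{t,\theta}^2\,d\theta$.
\end{proof}

\subsection{Two rounding lemmas}

\begin{lemma}\label{lattice}
Let $S$ be a finite set and $\|\cdot\|$ a Euclidean seminorm on $\R^S$ vanishing exactly on the constants. Assume that, for every partition of $S$ into at least two classes, there are $p,q$ in different classes such that $|a_p-a_q|\leq\|a\|$ for all $a$ constant on each class. Let $m\in\R^S$ have an integer sum. Then there is a random $n\in\Z^S$ with the same sum such that
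\[
\mathbb P\big(|\langle n-m,a\rangle|>x\|a\|\big)\leq2e^{-x^2/2}\qquad(a\in\R^S,\ x>0).
\]
\end{lemma}

\begin{proof}
Give the hyperplane of vectors with sum $0$ the dual Euclidean norm. Start from the partition into points, and repeatedly merge the classes of the pair $(p_k,q_k)$ provided by the assumption. The vectors $v_k=e_{p_k}-e_{q_k}$, $1\leq k<\#S$, form a basis of the hyperplane. Let $(v_k^*)$ be its Gram--Schmidt orthogonalization. By duality, the norm of $v_k^*$ is the supremum of $\langle v_k,a\rangle$ over the $a$ with $\|a\|\leq1$ that annihilate $v_1,\ldots,v_{k-1}$. These $a$ are constant on the classes of the $k$-th partition, so this norm is at most $1$.

Start from any $n\in\Z^S$ with the right sum. For $k=\#S-1,\ldots,1$, add to $n$ a random integer multiple of $v_k$, so that the coefficient $\xi_k$ of $v_k^*$ in $n-m$ lies in $[-1,1]$ and has conditional mean $0$. This does not alter the coefficients of higher index. In the end $n-m=\sum\xi_kv_k^*$. Bessel's inequality gives $\sum\langle v_k^*,a\rangle^2\leq\|a\|^2$, and Azuma's inequality finishes the proof.
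\end{proof}

\begin{lemma}\label{atoms}
Let $\nu$ be a positive measure of integer mass $n$ on a compact set $E\subset\overline{B(p,r)}$. Assume that every square of side $\eta$ has mass at most $1/4$, and that $2n\eta\leq r$. Then there is a random set $Z\subset E$ of $n$ points at mutual distances at least $\eta/10$, such that $\mathbb E\sum_{z\in Z}\delta_z=\nu$ and
\[
\Big|\sum_{z\in Z}(z-p)^j-\int(y-p)^j\,d\nu(y)\Big|\leq4j\,r^j\qquad(j\geq1).
\]
\end{lemma}

\begin{proof}
Take a grid of half-open squares of side $\eta$. Move the mass of each square to a random point, drawn from the normalized restriction of $\nu$ to that square. Link two of these points if their distance is less than $\eta/10$. A component has at most four points, because five linked points would lie in at most four squares. Move the mass of each component to one of its points, chosen with probability proportional to its mass. We obtain $\eta/10$-separated atoms with weights in $(0,1]$, and the expectation is still $\nu$. No mass has moved by more than $2\eta$, so the $j$-th moment has changed by at most $2n\eta\,jr^{j-1}\leq jr^j$.

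Suppose that $k>0$ weights are not integers. Then $k\geq2$. There is a nonzero real perturbation of these weights that preserves the mass and the moments of orders $j\leq(k-2)/2$, since these are at most $k-1$ real conditions. Follow it in one direction or the other until some weight reaches $0$ or $1$, with probabilities that preserve the expectation. Repeat until all weights are $0$ or $1$. The $j$-th moment is unchanged as long as $k\geq2j+2$. Afterwards at most $2j+1$ weights vary, so it changes by at most $(2j+1)r^j$.
\end{proof}

\section{Proof of the lower bounds}

Fix $Z\subset K$ with $N$ points. Write $\Lambda=\Lambda(Z,K)$, $\zeta_\theta=\zeta_{1/N,\theta}$, $\rho_\theta=\rho_{1/N,\theta}$, and
\[
\omega(z)=\prod_{k}(z-z_k),\quad h=\frac1\omega,\quad
\nu=\sum_k\frac{\delta_{z_k}}{|\omega'(z_k)|},\quad V(z)=\int\frac{d\nu(y)}{|z-y|}.
\]
We have $|\omega|V=\sum|l_k|$. The Bernstein--Walsh inequality, applied to the polynomials $\sum\alpha_kl_k$ with $|\alpha_k|=1$, gives
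\begin{equation}\label{BW}
|\omega(\zeta_\theta)|\,V(\zeta_\theta)\leq e\Lambda .
\end{equation}
The partial fraction expansion of $h$ gives
\begin{equation}\label{deriv}
|h^{(j)}(z)|\leq j!\int\frac{d\nu(y)}{|z-y|^{j+1}}\qquad(j\geq0).
\end{equation}

\subsection{The lower bound in Theorem~\ref{main}}

Since $\Lambda_N(K)\leq N$, we may assume $\Lambda\leq N$. Put $A=4\ln N$. On $\Gamma_{1/N}$, by \eqref{BW}, \eqref{deriv} and Lemma~\ref{koebe}(i),
\[
c\,\nu(K)/N\leq|h|\leq CN^2\nu(K).
\]
The maximum principle for $w^Nh(\psi(w))$ gives $|h|\leq CN^{-2}\nu(K)$ on $\Gamma_{A/N}$. So, for large $N$, $|h(\zeta_{A/N,\theta})|\leq|h(\zeta_\theta)|/2$. By Lemma~\ref{koebe}(i), the quantities $\rho_{t,\theta}$ and $|\zeta_{t,\theta}-y|$, $y\in K$, vary by a factor at most $A^C$ for $1/N\leq t\leq A/N$. Therefore
\begin{equation}\label{ray}
V(\zeta_\theta)\leq2e\Lambda\int_{1/N}^{A/N}|h'(\zeta_{t,\theta})|\,\rho_{t,\theta}\frac{dt}t
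\leq A^C\Lambda\,\rho_\theta\int\frac{d\nu(y)}{|\zeta_\theta-y|^2}.
\end{equation}

Fix $z\in K$ and $R>0$, and let $\Theta=\{\theta:R\leq|\zeta_\theta-z|<2R\}$. For $\theta\in\Theta$,
\[
V(\zeta_\theta)\geq\frac W2,\qquad\text{where } W=\int\frac{d\nu(y)}{R+|y-z|}.
\]
We claim that for $y\in K$
\[
N\int_\Theta\frac{\rho_\theta^2\,d\theta}{|\zeta_\theta-y|^2}\leq C\ln N\,\frac R{R+|y-z|}.
\]
If $|y-z|\geq4R$, this follows from Lemma~\ref{koebe}(iii) at the point $z$. Otherwise apply that estimate at $y$, on $O(\ln N)$ dyadic annuli.

Now multiply \eqref{ray} by the arc length $N\rho_\theta\,d\theta$, integrate over $\Theta$, and divide by $W$. The part of $\Gamma_{1/N}$ corresponding to $\Theta$ has length at most $A^C\Lambda R$. Summing over $O(\ln N)$ dyadic values of $R$ gives $J_N(K)\leq(\ln N)^C\Lambda$. \qed

\subsection{Proof of Theorem~\ref{faber}}

We denote by $\GM(f)=\exp\big(\frac1{2\pi}\int_0^{2\pi}\ln f\big)$ the geometric mean. Put
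\[
k_\theta(y)=\Big(\frac{\rho_\theta}{\rho_\theta+|\zeta_\theta-y|}\Big)^4,\qquad
T(\theta)=N\int_0^{2\pi}k_\theta(\zeta_\varphi)\,d\varphi .
\]
A point may be close to $\Gamma_{1/N}$ at many different scales. The next lemma removes this overlap at a bounded cost.

\begin{lemma}\label{weight}
For all $y\in\C$, $N\int_0^{2\pi}k_\theta(y)T(\theta)^{-1/2}d\theta\leq C$. Moreover $\GM(T)\leq C$.
\end{lemma}

\begin{proof}
Let $R_\theta=\rho_\theta+|\zeta_\theta-y|$, and let $R_0=\min R_\theta$ be attained at $\theta_0$. Note that $R_\theta/R_0\leq CN^2$. By Lemma~\ref{koebe}(ii), there is an absolute $\kappa\in(0,1/2)$ such that $|\zeta_\varphi-y|\leq CR_\theta$ whenever $|\varphi-\theta_0|\leq\min\{\pi,(R_\theta/R_0)^\kappa/N\}$. For these $\varphi$ we have $k_\theta(\zeta_\varphi)\geq c\,k_\theta(y)$. Hence $T(\theta)\geq c\,k_\theta(y)(R_\theta/R_0)^\kappa$, and
\[
k_\theta(y)T(\theta)^{-1/2}\leq C(\rho_\theta/R_\theta)^2(R_0/R_\theta)^{\kappa/2}.
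\]
By Lemma~\ref{koebe}(iii), the set $\{2^jR_0\leq R_\theta<2^{j+1}R_0\}$ contributes at most $C2^{-j\kappa/2}$. This proves the first assertion. Taking $y=\zeta_\varphi$ and integrating in $\varphi$ gives $\int T^{1/2}\leq C$, which implies the second.
\end{proof}

Let $a(\theta)=T(\theta)^{-1/2}\rho_\theta^5\,|h^{(4)}(\zeta_\theta)|$. For any $x,y$ we have
\[
|x-y|\leq(\rho_\theta+|x-\zeta_\theta|)\,k_\theta(y)^{-1/4}.
\]
For $y\in K$, Lemma~\ref{koebe}(i) gives $k_\theta(y)^{5/4}\geq c\rho_\theta^5/|\zeta_\theta-y|^5$. So Lemma~\ref{weight} and \eqref{deriv} yield
\[
V(x)\geq cN\int_0^{2\pi}T(\theta)^{-1/2}\int\frac{k_\theta(y)}{|x-y|}\,d\nu(y)\,d\theta
\geq cN\int_0^{2\pi}\frac{a(\theta)\,d\theta}{\rho_\theta+|x-\zeta_\theta|}.
\]
Taking $x=\zeta_\varphi$ and using Lemma~\ref{koebe}(ii), we get
\begin{equation}\label{Vlow}
V(\zeta_\varphi)\geq cN\int_{1/N}^\pi\frac{a(\varphi+\alpha)}{|\zeta_{\varphi+\alpha}-\zeta_\varphi|}\,d\alpha .
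\end{equation}

The functions $\psi'(w)$, $w^{-N}\omega(\psi(w))$ and $(\psi(e^{i\alpha}w)-\psi(w))/w$ are holomorphic and zero-free for $1<|w|\leq\infty$. The function $w^{N+4}h^{(4)}(\psi(w))$ is holomorphic there, with modulus at least $N^4$ at infinity. By Jensen's formula,
\[
\GM(\rho_\theta)\geq\frac1N,\quad \GM(|\omega(\zeta_\theta)|)=e,\quad
\GM(|\zeta_{\theta+\alpha}-\zeta_\theta|)\leq e\alpha,\quad\GM(|h^{(4)}(\zeta_\theta)|)\geq cN^4 .
\]
With Lemma~\ref{weight} this gives $\GM(a)\geq c/N$. The geometric mean is concave and homogeneous, hence superadditive. So \eqref{BW} and \eqref{Vlow} give
\[
\Lambda\geq\GM\big(V(\zeta_\varphi)\big)\geq c\int_{1/N}^\pi\frac{d\alpha}\alpha\geq c\ln N. \qed
\]

\section{Proof of the upper bound}

We fix $\delta\in(0,1/40]$, smaller than a suitable absolute constant, and we assume that $N$ is large in terms of $\delta$ only. We shall find nodes with $|l_k|\leq N^{C\delta}$ on $K$ and $\Lambda(Z,K)\leq N^{C\delta}J_N(K)$. Put
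\[
M=(\ln N)^{3/4},\qquad t=M/N,\qquad D=\{g<t\},\qquad s_z=\dist(z,\Gamma_t).
\]
Then $D$ is a Jordan domain of diameter at most $C$ that contains $K$. By Lemma~\ref{koebe}(i), $\delta s_z\geq N^{-2}$ for $z\in K$.

\subsection{A family of small conductors}

Let $G$ be the Green function of $D$. Choose a finite set $S\subset K$ that maximizes
\[
\#S-\sum_{\{p,q\}\subset S,\ p\neq q}G(p,q).
\]
It exists because $G$ is lower semicontinuous and has a positive lower bound on $K\times K$. Put $P=\sum_{p\in S}G(\cdot,p)$. Comparing $S$ with the sets obtained by removing or adding one point, we find
\begin{equation}\label{extremal}
\sum_{q\in S\setminus\{p\}}G(p,q)\leq1\quad(p\in S),\qquad P\geq1\ \text{ on }K.
\end{equation}
Since $G(z,p)\geq\ln(s_p/|z-p|)$, it follows that
\begin{equation}\label{sep}
|p-q|\geq\max(s_p,s_q)/3\qquad(p\neq q\text{ in }S).
\end{equation}
The disks $B_p=B(p,s_p/10)$ thus have disjoint closures. Comparing with $\int_D(N^{-2}+|z-y|)^{-2}$, taken in $y$ with respect to area, we obtain
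\begin{equation}\label{pack}
\sum_{p\in S}\Big(\frac{s_p}{s_p+|z-p|}\Big)^2\leq C\ln N\qquad(z\in\overline D).
\end{equation}

Let $E_p$ be the component of $K\cap\overline{B(p,\delta s_p)}$ that contains $p$. It is a continuum of diameter at least $\delta s_p$. Let $F=\bigcup E_p$. Note that $\dist(\partial B_p,F)\geq s_p/20$.

Let $v$ be the continuous function on $\overline D$ that equals $1$ on $F$, vanishes on $\partial D$, and is harmonic in $D\setminus F$. Let $u_0$ be $N$ times the Green function of $F$ with pole at infinity, extended by $0$. Let $m_p$ be the mass of its Riesz measure on $E_p$, so that $\sum m_p=N$.

\begin{lemma}\label{conductors}
We have $v\geq c_\delta$ on $K$ and $u_0\leq C_\delta M$ on $\overline D$. For each $p\in S$ we have $u_0\geq M/2$ on $\partial B_p$ and $m_p\geq c_\delta M$. In particular $\#S\leq N$.
\end{lemma}

\begin{proof}
By Koebe's theorem, $G(\cdot,p)\leq C$ on $\partial B_p$. By \eqref{extremal}, \eqref{sep} and Harnack's inequality, $P\leq C$ on $\partial B_p$. On the other hand $P\geq\ln(1/\delta)$ on $F$. So $v\leq P/\ln(1/\delta)\leq1/2$ on $\partial B_p$, provided $\delta$ is small.

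Since $E_p$ is a continuum of diameter at least $\delta s_p$ and $B(p,s_p)\subset D$, we have $v\geq c_\delta$ on $\overline{B_p}$. The maximum principle gives $v\geq c_\delta P$ on $D\setminus\bigcup B_p$. With \eqref{extremal}, $v\geq c_\delta$ on $K$.

Let $x=\max_Ku_0$. Since $F\subset K$, we have $Ng\leq u_0\leq Ng+x$ everywhere. Hence
\[
M(1-v)\leq u_0\leq(M+x)(1-v)\quad\text{on }\overline D .
\]
On $K$ this gives $x\leq(M+x)(1-c_\delta)$, so $x\leq C_\delta M$. Both estimates for $u_0$ follow.

Finally, write $u_0$ in $B_p$ as a harmonic function, which is at least $M/2$, minus a Green potential of mass $m_p$. Integrating against the equilibrium measure of $E_p$ gives $M/2\leq m_p\ln(1/\delta)$.
\end{proof}

\subsection{The key estimate}

For $a\in\R^S$, let $\hat a$ be the bounded continuous function on $\C$ that equals $a_p$ on $E_p$ and is harmonic outside $F$. Define a symmetric matrix $L$ and a quadratic form $\DD$ by
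\[
\langle La,b\rangle=\frac1{2\pi}\int_\C\nabla\hat a\cdot\nabla\hat b,\qquad\DD(a)=\langle La,a\rangle .
\]
The kernel of $L$ consists of the constants, and its range consists of the vectors with sum $0$. By Green's formula, $-2\pi(La)_p$ is the outward flux of $\hat a$ through $\partial B_p$. Also,
\begin{equation}\label{green}
\frac1{2\pi}\int_\C\nabla\hat a\cdot\nabla f=\sum_p(La)_pf_p
\end{equation}
for every bounded continuous $f$ with finite Dirichlet integral that equals a constant $f_p$ on each $E_p$. We write $|\cdot|$ for the $\ell^2$ norm on $\R^S$.

\begin{proposition}\label{key}
There is a constant $H=H(\delta)$ with the following property. For every partition of $S$ into at least two classes, there are $p,q$ in different classes such that
\[
|a_p-a_q|\leq\delta\,\DD(a)^{1/2}+H\,|La|
\]
for all $a\in\R^S$ that are constant on each class.
\end{proposition}

\begin{proof}
Let $p_0,q_0$ be a closest pair of points in different classes, and let $r=|p_0-q_0|$. Link two points of $S$ if their distance is less than $r$, and call the resulting components \emph{clusters}. Each cluster lies in one class. Call $p$ \emph{tight} if $s_p\leq3r$. By \eqref{sep}, $p_0$ and $q_0$ are tight, and so are all the points of a cluster with at least two points.

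Put $F_p=F\cap\overline{B(p,r/2)}$. If $E_q$ meets this disk, then $|p-q|\leq r/2+3\delta|p-q|$, so $|p-q|<r$. Hence $\hat a=a_p$ on $F_p$ whenever $a$ is constant on each class.

\medskip
\emph{Step 1: if $p$ is tight, then $\capa F_p\geq c_\delta r$.}
Let $\kappa\in(0,1/4)$ be small in terms of $\delta$. If $s_p\geq\kappa r$, it suffices to note that $E_p\subset F_p$.

Suppose that $s_p<\kappa r$. The set $K\cap\overline{B(p,\kappa r)}$ contains a continuum $Y$ of diameter at least $\kappa r$. Each point of $Y$ is within $2\kappa r$ of the unbounded connected set $\C\setminus D$. By Beurling's estimate, the harmonic measure of $\partial B(p,r/2)$ in $D\cap B(p,r/2)$ is at most $C\sqrt\kappa$ on $Y$. Let $w$ be the capacitary potential of $F_p$ in $B(p,r)$. The maximum principle gives $v\leq w+C\sqrt\kappa$ on $Y$. So, by Lemma~\ref{conductors} and the choice of $\kappa$, $w\geq c_\delta$ on $Y$.

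Now $w$ is the Green potential of a measure $\sigma$ on $F_p$, and on $\overline{B(p,r/2)}$ the Green kernel is $\ln(r/|x-y|)+O(1)$. Integrating $w$ against the equilibrium measure of $Y$ gives $\sigma(F_p)\geq c_\delta$. Integrating $w\leq1$ against $\sigma$ gives $\ln(r/\capa F_p)\leq C+1/\sigma(F_p)$. This proves the claim.

\medskip
\emph{Step 2: large clusters are long.}
Let $\ell\geq100$, to be chosen in terms of $\delta$. Consider a cluster $X\subset B(p_0,3\ell^2r)$ with at least two points. The set $U_X=\bigcup_{p\in X}B(p,0.6\,r)$ is connected. Let $O_X$ be the unbounded component of $\C\setminus\overline{U_X}$. Its boundary is connected. It is at distance at least $r/10$ from $F$: for $p\in X$ use $\delta s_p\leq r/10$, and for $q\notin X$ use $\delta s_q\leq3\delta\dist(q,X)$ and $\dist(q,X)\geq r$.

Suppose that $\partial O_X$ meets $K$. At such a point $u_0\leq C_\delta M$. Harnack's inequality along a chain of at most $C\ell^4$ disks gives $u_0\leq C_{\delta,\ell}M$ on $\partial O_X$, hence on $U_X$. By Jensen's formula, each disk $B(p,r/4)$ with $p\in X$ has Riesz mass at most $C_{\delta,\ell}M$. At most $C\ell^4$ of these disks cover $\bigcup_{p\in X}E_p$. Since $m_p\geq c_\delta M$, we get $\#X\leq Q$ for some $Q=Q(\delta,\ell)\geq2$.

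Call a cluster \emph{large} if it has more than $Q$ points. Since $K$ is connected, we have shown that $K\cap O_X=\emptyset$ for every large cluster $X\subset B(p_0,3\ell^2r)$.

We deduce that \emph{if $X$ and $X'$ are two different large clusters, then neither is contained in $B(p_0,\ell^2r)$}. Indeed, suppose that $X$ is. Then $K\cap O_X=\emptyset$, so $K\subset B(p_0,3\ell^2r)$, and therefore $K\cap O_{X'}=\emptyset$ as well. Take a point of $X\cup X'$ with the largest real part. The horizontal ray going to the right from it stays at distance at least $r$ from the other cluster. So this point of $K$ lies in $O_X$ or in $O_{X'}$, a contradiction.

\medskip
\emph{Step 3: the case where two large clusters $X^+,X^-$ in different classes meet $B(p_0,\ell r)$.}
We choose $p\in X^+$ and $q\in X^-$. Let $J=\lfloor\log_{10}\ell\rfloor$ and $R_j=10^j\ell r$ for $0\leq j<J$. By Step 2, both clusters cross all the annuli $A_j=\{R_j\leq|z-p_0|\leq2R_j\}$ in steps shorter than $r$.

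Fix $j$ and a sign, and put $k=\lfloor R_j/(4r)\rfloor$. Choose $p_1,\ldots,p_k\in X^\pm$ with
\[
R_j+3ir\leq|p_i-p_0|\leq R_j+(3i+1)r .
\]
The sets $F_{p_i}$ lie in $A_j$, and $\dist(F_{p_i},F_{p_{i'}})\geq|i-i'|r$. Let $\sigma_j^\pm$ be the average of their equilibrium measures. By Step 1, its logarithmic energy is at most
\[
\frac1k\ln\frac1{c_\delta r}+\frac1{k^2}\sum_{i\neq i'}\ln\frac1{|i-i'|r}\leq\ln\frac1{R_j}+C_\delta .
\]
So $\sigma_j=\sigma_j^+-\sigma_j^-$ satisfies $I(\sigma_j)\leq C_\delta$. If $i<j$, $x\in A_i$ and $y\in A_j$, then $\ln|x-y|=\ln|y-p_0|+O(10^{i-j})$. Since $\sigma_i$ has mass $0$, the mutual energy of $\sigma_i$ and $\sigma_j$ is $O(10^{i-j})$. Thus $\sigma=J^{-1}\sum\sigma_j$ has $I(\sigma)\leq C_\delta/J$. As $\int\hat a\,d\sigma=a_p-a_q$, inequality \eqref{energy} gives
\begin{equation}\label{caseone}
|a_p-a_q|\leq C_\delta\sqrt{\DD(a)/\ln\ell}.
\end{equation}

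\medskip
\emph{Step 4: the case where all the large clusters that meet $B(p_0,\ell r)$, if any, lie in one class.}
We choose $(p,q)=(p_0,q_0)$. Subtracting a constant, we may assume that $a=0$ on these large clusters. Different clusters are at distance at least $r$, so at most $C\ell^2Q$ other points of $S$ lie in $B(p_0,\ell r)$.

Let $d=|a_{p_0}-a_{q_0}|$. One half of the interval between $a_{p_0}$ and $a_{q_0}$ does not contain $0$ in its interior. After changing the sign of $a$ if necessary, this half is $[\alpha,\alpha+d/2]$ with $\alpha\geq0$. Put
\[
w=\min\{(\hat a-\alpha)^+,d/2\}.
\]
Then $w=0$ on one of the sets $F_{p_0},F_{q_0}$, and $w=d/2$ on the other. Extend $w$ from $B(p_0,4r)$ to the plane by reflection, and apply \eqref{energy} to the difference of the equilibrium measures of these two sets. By Step 1,
\begin{equation}\label{lowd}
d^2\leq C_\delta\int_{B(p_0,4r)}|\nabla w|^2 .
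\end{equation}

We now need a cutoff that is constant on each conductor. Let $\tau:\C\to\C$ be the identity outside the disks $B_{p'}$, $p'\in S$. On $B_{p'}$, let it send $\overline{B(p',\delta s_{p'})}$ to $p'$ and stretch the remaining annulus linearly along the radii. This map is $2$-Lipschitz. By \eqref{sep}, $|\tau(z)-p_0|/|z-p_0|\in[1/2,2]$ outside $B_{p_0}$. Let $\chi_0(x)$ equal $1$ for $x\leq10r$, vanish for $x\geq\ell r$, and be affine in $\ln x$ in between. Then $\chi(z)=\chi_0(|\tau(z)-p_0|)$ equals $1$ on $B(p_0,4r)$, is constant on each $E_{p'}$, and satisfies $\int|\nabla\chi|^2\leq C/\ln\ell$.

Apply \eqref{green} to $f=\chi^2w$. We have $0\leq f\leq d/2$, and at most $C\ell^2Q$ of the values $f_{p'}$ are nonzero. Since $\nabla\hat a\cdot\nabla w=|\nabla w|^2$,
\[
\int\chi^2|\nabla w|^2=2\pi\sum_{p'}(La)_{p'}f_{p'}-2\int\chi w\,\nabla\hat a\cdot\nabla\chi
\leq Cd\Big(\ell\sqrt Q\,|La|+\sqrt{\DD(a)/\ln\ell}\Big).
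\]
Together with \eqref{lowd}, this gives
\begin{equation}\label{casetwo}
d\leq C_\delta\sqrt{\DD(a)/\ln\ell}+C_\delta\,\ell\sqrt Q\,|La| .
\end{equation}

The constants $C_\delta$ in \eqref{caseone} and \eqref{casetwo} do not depend on $\ell$. It remains to choose $\ell$ so that $C_\delta/\sqrt{\ln\ell}\leq\delta$.
\end{proof}

\subsection{Integer charges}

\begin{proposition}\label{integer}
There are positive measures $\nu_p$ on $E_p$, with integer masses $n_p\leq C_\delta M$ and $\sum n_p=N$, and there is a constant $u_*$, such that
\[
u(z)=u_*+\sum_p\int\ln|z-y|\,d\nu_p(y)
\]
satisfies $|u|\leq C\delta\ln N$ on $\overline D$. Moreover $\nu_p(B(y,r))\leq C_\delta M\sqrt{r/s_p}$ for all $y\in E_p$ and $r>0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{key}, Lemma~\ref{lattice} applies to
\[
\|a\|^2=2\delta^2\DD(a)+2H^2|La|^2
\]
and to $m=(m_p)$. It gives a random $n=(n_p)$. Let $\phi\in\R^S$ solve $L\phi=m-n$. If $x\in\R^S$ has sum $0$ and $La=x$, then $\langle\phi,x\rangle=\langle m-n,a\rangle$. So, except with probability at most $2N^{-9/2}$,
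\begin{equation}\label{tail}
|\langle\phi,x\rangle|\leq3\sqrt{\ln N}\,\big(2\delta^2\DD(a)+2H^2|x|^2\big)^{1/2}.
\end{equation}
We use this for two families of vectors $x$.

First take $x=e_p-e_q$, so that $\DD(a)=a_p-a_q$. The difference of the equilibrium measures of $E_p$ and $E_q$ has energy at most $C\ln N$. So \eqref{energy} gives $\DD(a)\leq C\ln N$, and \eqref{tail} gives $|\phi_p-\phi_q|\leq C\delta\ln N$.

Next fix $z\in\partial B_p$, and define $x$ by $\langle b,x\rangle=\hat b(z)-b_p$ for all $b\in\R^S$. Then $x+e_p$ is a probability vector, so $x$ has sum $0$ and $|x|\leq2$. Apply \eqref{energy} to the uniform probability measure on $\partial B(z,s_p/40)$ minus the equilibrium measure of $E_p$. This gives $\DD(a)=\hat a(z)-a_p\leq C_\delta\DD(a)^{1/2}$. Hence $\DD(a)\leq C_\delta$, and \eqref{tail} gives $|\hat\phi(z)-\phi_p|\leq C_\delta\sqrt{\ln N}$.

With positive probability these estimates hold for all pairs $p,q$ and for $N$ equally spaced points on each circle $\partial B_p$, since there are at most $2N^2$ conditions. Fix such an outcome. Adding a constant to $\phi$, we have $|\hat\phi|\leq C\delta\ln N$ everywhere. Then $|\nabla\hat\phi|\leq C(\ln N)/s_p$ on $\partial B_p$, and so $|\hat\phi-\phi_p|\leq M/4$ on the whole circle.

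Put $u=u_0+\hat\phi$. By Lemma~\ref{conductors}, $|u|\leq C\delta\ln N$ on $\overline D$. The function $u-\phi_p$ vanishes on $E_p$, is harmonic in $B_p\setminus E_p$, and lies between $M/4$ and $C_\delta M$ on $\partial B_p$. It is therefore nonnegative and subharmonic in $B_p$. Its Riesz measure $\nu_p$ has mass $m_p-(L\phi)_p=n_p$. The function $u$ differs from the potential in the statement by a bounded harmonic function on $\C$, that is, by a constant.

Finally, Beurling's estimate gives $u(z)-\phi_p\leq C_\delta M\sqrt{\dist(z,E_p)/s_p}$ in $B_p$. The bounds for $n_p$ and $\nu_p(B(y,r))$ follow from Jensen's formula.
\end{proof}

\subsection{The nodes and the end of the proof}

Let $\eta_p=s_p/(\ln N)^2$. By Proposition~\ref{integer}, a square of side $\eta_p$ has $\nu_p$-mass at most $C_\delta M/\ln N\leq1/4$, and $2n_p\eta_p\leq\delta s_p$. Apply Lemma~\ref{atoms} to each $\nu_p$ independently, with $r=\delta s_p$. We obtain sets $Z_p\subset E_p$, whose union $Z$ consists of $N$ distinct points of $K$. Put
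\[
\omega_p(z)=\prod_{y\in Z_p}(z-y),\qquad
\Delta_p(z)=\ln|\omega_p(z)|-\int\ln|z-y|\,d\nu_p(y).
\]
For $z\notin B_p$ the variable $\Delta_p(z)$ has mean $0$. Expanding the logarithm around $p$, we get
\[
|\Delta_p(z)|\leq4\sum_{j\geq1}\Big(\frac{\delta s_p}{|z-p|}\Big)^j\leq\frac{C\delta s_p}{s_p+|z-p|}.
\]

Let $\Delta=\sum\Delta_p$. By \eqref{pack} and Hoeffding's inequality, at any given point of a circle $\partial B_p$ we have $|\Delta|\leq C\delta\ln N$ except with probability at most $2N^{-3}$. Choose $Z$ so that this holds at $N$ equally spaced points of each circle. Since $|\nabla\Delta|\leq CN/s_p$ on $\partial B_p$, it then holds on all the circles, with a larger $C$. By the maximum principle it holds everywhere outside $\bigcup B_p$, because $\Delta$ is harmonic there and vanishes at infinity.

The polynomial $\Pi=e^{u_*}\prod_p\omega_p$ satisfies $\ln|\Pi|=u+\Delta$. Therefore
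\begin{equation}\label{Pi}
|\Pi|\leq N^{C\delta}\ \text{ on }\overline D,\qquad|\Pi|\geq N^{-C\delta}\ \text{ on each }\partial B_p .
\end{equation}
Let $z_k\in Z_p$. The polynomial $\Pi/\omega_p$ has no zero in $\overline{B_p}$, and $|\omega_p|\leq s_p^{n_p}$ on $\partial B_p$. By the minimum principle and the separation of the points of $Z_p$,
\[
|\Pi'(z_k)|\geq N^{-C\delta}s_p^{-n_p}(\eta_p/10)^{n_p-1}\geq N^{-C\delta}/s_p .
\]
Here we used that $n_p\ln\ln N=o(\ln N)$. By \eqref{Pi} and the maximum principle in $B_p$, we have $|\Pi(z)/(z-z_k)|\leq N^{C\delta}/(s_p+|z-p|)$ on $\overline D$. Hence
\begin{equation}\label{flip}
|l_k(z)|=\Big|\frac{\Pi(z)}{(z-z_k)\Pi'(z_k)}\Big|\leq N^{C\delta}\frac{s_p}{s_p+|z-p|}\qquad(z\in K).
\end{equation}
In particular all the FLIPs are bounded by $N^{C\delta}$.

It remains to sum these estimates. The curve $\Gamma_t$ surrounds $p$ and touches $\partial B(p,s_p)$, so its length inside $B(p,2s_p)$ is at least $s_p$. By \eqref{pack}, a point of $\Gamma_t$ belongs to at most $C\ln N$ of these disks. So for $z\in K$
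\[
\sum_p\frac{s_p}{s_p+|z-p|}\leq2\sum_p\int_{\Gamma_t\cap B(p,2s_p)}\frac{|d\zeta|}{|\zeta-z|}
\leq C\ln N\int_{\Gamma_t}\frac{|d\zeta|}{|\zeta-z|}.
\]
The last integral is $2\pi$ times the mean of $|w\psi'(w)/(\psi(w)-z)|$ on $|w|=e^t$. This is the modulus of a function holomorphic for $1<|w|\leq\infty$, so the mean is nonincreasing in $t$. As $t\geq1/N$, the integral is at most $J_N(K)$. With \eqref{flip} and $n_p\leq C_\delta M$, we obtain $\Lambda(Z,K)\leq N^{C\delta}J_N(K)$. Choosing $\delta$ with $C\delta\leq\eps$ completes the proof of Theorem~\ref{main}. \qed

\section{Proof of the applications}

\begin{proof}[Proof of Theorem~\ref{worst}]
Since $|\zeta-z|\leq C$ for $\zeta\in\Gamma_{1/N}$ and $z\in K$, we have $\sup_KJ_N(K)\geq c\lambda_N$.

For the converse, fix $z\in K$ and an integer $m\geq1$. The classical root transform
\[
\psi_m(w)=(\psi(w^m)-z)^{1/m}=w+\cdots
\]
is univalent in $|w|>1$, and the complement of its image is a continuum of capacity $1$. The level curve of height $1/(mN)$ of this continuum covers $\Gamma_{1/N}$ exactly $m$ times, and its length is $\int_{\Gamma_{1/N}}|\zeta-z|^{1/m-1}|d\zeta|$. Since $|\zeta-z|\geq cN^{-2}$ on $\Gamma_{1/N}$,
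\[
J_N(K)\leq CN^{2/m}\lambda_{mN}\leq C_mN^{2/m}\lambda_N .
\]
The last inequality follows from Lemma~\ref{koebe}(i). As $m$ is arbitrary, $\sup_KJ_N(K)=N^{o(1)}\lambda_N$. The result follows from Theorem~\ref{main}, which is uniform in $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{conv}]
Choose $N$ nodes with Lebesgue constant at most $2\Lambda_N(K)\leq N^{\beta+o(1)}$. The interpolation error is then at most $N^{\beta-\alpha+o(1)}$, which tends to $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{examples}]
Assume that $\partial\Omega$ is Ahlfors regular with constant $A$, and let $z\in K$. Since $\partial\Omega$ is connected, its part in $B(z,Cr)$ can be covered by $CAr/\varrho$ disks of radius $\varrho$, for $\varrho\leq Cr$. By Lemma~\ref{koebe}(i), the part of $\Gamma_{1/N}\cap B(z,r)$ where $\varrho\leq\rho_{1/N,\theta}<2\varrho$ is empty unless $\varrho\leq Cr$, and it is covered by $CAr/\varrho$ disks of radius $C\varrho$. By Lemma~\ref{koebe}(iii), it has length at most $C\varrho$ in each of them. Summing over dyadic values of $\varrho$ and $r$ gives $J_N(K)\leq CA\ln^2N$, and Theorem~\ref{main} applies.

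Now assume that $\partial\Omega$ is a quasicircle of dimension $d>1$. Then $\psi$ is H\"older continuous of some order $\alpha>0$ up to the unit circle \cite{Pom}. So every point of $\partial\Omega$ is within $\varrho=C_KN^{-\alpha}$ of $\Gamma_{1/N}$. If $\lambda$ is the length of this curve, $\partial\Omega$ is covered by $C\lambda/\varrho$ disks of radius $2\varrho$. Any such cover has at least $\varrho^{-d+o(1)}$ disks. Hence $J_N(K)\geq c\lambda\geq N^{\alpha(d-1)-o(1)}$, and we conclude by the lower bound in Theorem~\ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} V. Andrievskii, \emph{On Chebyshev polynomials in the complex plane}, Acta Math. Hungar. 152 (2017), 505--524.

\bibitem{AN} V. Andrievskii and F. Nazarov, \emph{A simple upper bound for Lebesgue constants associated with Leja points on the real line}, arXiv:2111.04607.

\bibitem{Ba} L. Babai, \emph{On Lov\'asz' lattice reduction and the nearest lattice point problem}, Combinatorica 6 (1986), 1--13.

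\bibitem{BF} J. Beck and T. Fiala, \emph{``Integer-making'' theorems}, Discrete Appl. Math. 3 (1981), 1--8.

\bibitem{Be} D. Beliaev, \emph{Integral means spectrum of random conformal snowflakes}, Nonlinearity 21 (2008), 1435--1442.

\bibitem{CJ} L. Carleson and P. W. Jones, \emph{On coefficient problems for univalent functions and conformal dimension}, Duke Math. J. 66 (1992), 169--206.

\bibitem{CZ} C. K. Chui and L. Zhong, \emph{Order of uniform approximation by polynomial interpolation in the complex plane and beyond}, arXiv:2209.07101.

\bibitem{Fa} G. Faber, \emph{\"Uber die interpolatorische Darstellung stetiger Funktionen}, Jahresber. Deutsch. Math.-Verein. 23 (1914), 192--210.

\bibitem{GM} J. B. Garnett and D. E. Marshall, \emph{Harmonic Measure}, Cambridge University Press, 2005.

\bibitem{GP} A. Goncharov and Y. Paksoy, \emph{Lebesgue constants for Cantor sets}, arXiv:2111.02631.

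\bibitem{HS} H. Hedenmalm and S. Shimorin, \emph{Weighted Bergman spaces and the integral means spectrum of conformal mappings}, Duke Math. J. 127 (2005), 341--393.

\bibitem{Ir} A. Irigoyen, \emph{A uniform bound for the Lagrange polynomials of Leja points for the unit disk and applications in multivariate Lagrange interpolation}, arXiv:1411.5527; see also Ann. Polon. Math. 119 (2017).

\bibitem{Kl} P. Klein, \emph{Finding the closest lattice vector when it's unusually close}, Proc. 11th ACM--SIAM Symposium on Discrete Algorithms (2000), 937--941.

\bibitem{Ou} M. Ouna\"ies, \emph{A sharp bound on the Lebesgue constant for Leja points in the unit disk}, arXiv:1607.02006.

\bibitem{Pom} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.

\bibitem{Pou} C. Pouchol, \emph{Lebesgue constants of Leja sequences: a universal lower bound and improved upper bounds on the real line}, arXiv:2607.01836.

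\bibitem{To} V. Totik, \emph{The Lebesgue constants for Leja points are subexponential}, J. Approx. Theory 287 (2023), 105863.

\bibitem{TV} V. Totik and T. Varga, \emph{Chebyshev and fast decreasing polynomials}, Proc. London Math. Soc. 110 (2015), 1057--1098.

\bibitem{Yu} R. S. Yulmukhametov, \emph{Approximation of subharmonic functions}, Anal. Math. 11 (1985), 257--282.

\end{thebibliography}

\end{document}
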